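\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
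\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Euler in bounded domains is generically ill-posed]{The Euler equations in bounded domains are ill-posed\\ for an open and dense set of initial data in $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in a bounded domain $D\subset\R^d$, $d\geq 2$, the unforced incompressible Euler equations have infinitely many admissible weak solutions for an open and dense set of initial data in $L^2$. It suffices that the matrix $\int_D u_0\otimes u_0$ is not a multiple of the identity. This reverses the generic well-posedness found by Galeati on $\R^2$ and $\T^2$. In smooth planar domains we also determine which forces restore it. For generic initial data and generic forces in $C_tH^s_x$, the equations are well-posed if and only if $s\leq 1/2$, and in that case the solution is the vanishing viscosity limit of Navier--Stokes solutions with no-slip boundary conditions. The main argument combines convex duality, Kelvin's circulation theorem and convex integration.

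\medskip
\noindent\textbf{MSC Classification (2020):} 35Q31, 35A02, 35D30, 76D10.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the Euler equations in a bounded, connected, open set $D\subset\R^d$, $d\geq2$:
\begin{equation}\label{eq:euler}
\begin{cases}
\partial_t u+(u\cdot\nabla)u+\nabla p=f,\\
\nabla\cdot u=0,\quad u\cdot n|_{\partial D}=0,\quad u|_{t=0}=u_0.
\end{cases}
\end{equation}
Let $\sd(x)$ be the distance from $x$ to $\R^d\setminus D$ and set $D_\delta:=\{x\in D:\sd(x)<\delta\}$. Unless more is stated, we assume only that
\begin{equation}\label{eq:domain}
|D_\delta|\leq C\delta^\kappa\quad\text{for some }\kappa\in(0,1]\text{ and all }\delta>0.
\end{equation}
Lipschitz domains satisfy this with $\kappa=1$, and many fractal domains satisfy it with $\kappa<1$.

Let $\cV$ be the space of smooth, divergence free fields with compact support in $D$, and let $L^2_\sigma$ be its closure in $L^2$. We fix an arbitrary $T\in(0,+\infty)$, take $f\in C([0,T];L^2)$, and write $u_t=u(t,\cdot)$. As usual \cite{BSW14,Lio96}, a \emph{weak solution} is a weakly continuous map $u:[0,T]\to L^2_\sigma$ such that
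\begin{equation}\label{eq:weak}
\langle u_t,\varphi\rangle=\langle u_0,\varphi\rangle+\int_0^t\big[\langle u_r\otimes u_r,\nabla\varphi\rangle+\langle f_r,\varphi\rangle\big]\dd r\qquad\forall\,\varphi\in\cV,\ t\in[0,T].
\end{equation}
It is \emph{admissible} if, for all $t$,
\[
\|u_t\|_{L^2}^2\leq\cE_u(t):=\|u_0\|_{L^2}^2+2\int_0^t\langle f_r,u_r\rangle\dd r .
\]
These are the properties inherited by strong limits of Navier--Stokes solutions with no-slip boundary conditions.

Galeati \cite{Gal26} proved that on $\R^2$ and $\T^2$, for a residual set of $u_0\in L^2_\sigma$, the admissible solution exists, is unique, and is the vanishing viscosity limit. The data with infinitely many admissible solutions are thus dense \cite{SW12} but meagre. It is natural to ask what happens when the fluid has a boundary, where the vanishing viscosity limit is a long-standing open problem even for smooth data. We show that the generic behaviour is then the opposite one, in every dimension.

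\begin{definition}\label{def:wild}
Given $f$, we call $u_0\in L^2_\sigma$ \emph{wild} if there is a continuous function $\sigma>0$ on $(0,T]$ with the following property. For every continuous $\mu$ with $0\leq\mu<\sigma$, there are infinitely many weak solutions $u\in C([0,T];L^2_\sigma)$ with initial datum $u_0$ such that
\[
\|u_t\|_{L^2}^2=\cE_u(t)-\mu(t)\qquad\forall\,t\in(0,T],
\]
and infinitely many of them remain distinct when restricted to any given interval $[0,\tau]$, $\tau>0$.
\end{definition}

So a wild datum has both conservative and dissipative admissible solutions, and they branch immediately. For a harmonic polynomial $h$ on $\R^d$, set
\[
Q_h(u):=\int_D u\otimes u:\nabla^2h\dd x .
\]

\begin{theorem}\label{thm:main}
Let $d\geq2$, let $D$ satisfy \eqref{eq:domain} and let $f=0$. If $u_0\in L^2_\sigma$ and $Q_h(u_0)\neq0$ for some harmonic polynomial $h$, then $u_0$ is wild. In particular:
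\begin{itemize}
\item[a)] $u_0$ is wild whenever $\int_Du_0\otimes u_0\dd x$ is not a multiple of the identity matrix;
\item[b)] the wild data contain a subset of $L^2_\sigma$ which is open, dense and prevalent.
\end{itemize}
\end{theorem}

Prevalence is the infinite-dimensional notion of full measure from \cite{HSY92}. No regularity, roughness or symmetry of $u_0$ is assumed, so the theorem applies equally to data in $\cV$ and to data which are merely square integrable. For a smooth solution in a smooth domain one has $Q_h(u_t)=\int_{\partial D}p_t\,\partial_nh$. The hypothesis is therefore a weak way of saying that the initial pressure is not constant along the wall.

For classical solutions the same method settles the uniqueness question completely.

\begin{theorem}\label{thm:classical}
Let $d\geq2$, let $D$ be smooth and let $U\in C^\infty([0,T]\times\overline D)$ solve \eqref{eq:euler}. If $U$ vanishes on $[0,T]\times\partial D$, it is the only admissible weak solution with datum $U_0$. Otherwise there are infinitely many.
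\end{theorem}

The first half is the weak-strong uniqueness principle of \cite[Sec.~4.4]{Lio96}; the new part is its converse.

Our last theorem lets the force vary too, and identifies the regularity at which generic well-posedness returns. Set $\cX^s:=L^2_\sigma\times C([0,T];H^s(D;\R^2))$.

\begin{theorem}\label{thm:threshold}
Let $D\subset\R^2$ be smooth.
\begin{itemize}
\item[i)] If $s>1/2$, then $u_0$ is wild for all $(u_0,f)$ in an open and dense subset of $\cX^s$. Moreover, for each fixed $f$, this subset contains an open and dense set of $u_0$.
\item[ii)] If $0\leq s\leq1/2$, there is a residual set $\cG\subset\cX^s$ such that every $(u_0,f)\in\cG$ has exactly one admissible weak solution $u$. It belongs to $C([0,T];L^2_\sigma)$, satisfies $\|u_t\|_{L^2}^2=\cE_u(t)$, and is also unique among admissible measure-valued solutions.

Furthermore, let $\nu_n\to0^+$, $u_0^n\to u_0$ in $L^2_\sigma$ and $f^n\to f$ in $L^1([0,T];L^2)$. Then the Leray solutions of
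\begin{equation}\label{eq:NS}
\begin{cases}
\partial_tu^n+(u^n\cdot\nabla)u^n+\nabla p^n=\nu_n\Delta u^n+f^n,\\
\nabla\cdot u^n=0,\quad u^n|_{\partial D}=0,\quad u^n|_{t=0}=u^n_0
\end{cases}
\end{equation}
satisfy
\begin{equation}\label{eq:inviscid}
\lim_{n\to\infty}\Big[\sup_{t\in[0,T]}\|u^n_t-u_t\|_{L^2}^2+\nu_n\int_0^T\|\nabla u^n_t\|_{L^2}^2\dd t\Big]=0 .
\end{equation}
\end{itemize}
\end{theorem}

The proof of Theorem~\ref{thm:main} does not construct a subsolution by hand, which seems out of reach for a general $L^2$ datum. We suppose instead that no subsolution loses energy. Convex duality then shows that the solution is very well approximated, on suitable short time intervals, by smooth flows which vanish near the wall and deform the fluid by a bounded amount. Kelvin's theorem, applied to a field which runs along the wall, shows that such flows cannot sustain a tangential pressure gradient. This forces $Q_h(u_0)=0$. Hence some subsolution does lose energy, and convex integration turns it into infinitely many solutions.

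\begin{remark}
Some hypothesis on $u_0$ is needed: by Theorem~\ref{thm:classical}, a smooth radial vortex with compact support in a smooth planar domain is the only admissible solution with its datum. We do not claim that the solutions in Theorem~\ref{thm:main} are vanishing viscosity limits, and the no-slip inviscid limit for $f=0$ remains open. What the theorem shows is that, generically, this limit cannot be identified from \eqref{eq:weak} and the energy inequality alone.
\end{remark}

\subsection{Relations with the existing literature}

We group the related results by topic.

\textit{Wild initial data.}
De Lellis and Sz\'ekelyhidi \cite{DLS10} constructed the first data with infinitely many admissible solutions, and asked for a description of all such data. They are dense in $L^2_\sigma$ \cite{SW12}, also among H\"older continuous fields \cite{DRS21}. Explicit examples include the flat vortex sheet \cite{Sze11} and power-law vortices \cite{Men23}. The recent non-uniqueness results for unbounded vorticity \cite{Cho26,HQSZ26} concern a much smaller class of solutions and specially constructed data. To our knowledge, no nonempty $L^2$-open set of wild data was known for the incompressible Euler equations in any domain. By \cite{Gal26}, there is none on $\R^2$ or $\T^2$.

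\textit{The effect of the boundary.}
The closest earlier work is that of Bardos, Sz\'ekelyhidi and Wiedemann \cite{BSW14}, who showed by means of rotational flows in an annulus that weak-strong uniqueness can fail because of the boundary. Vasseur and Yang \cite{VY23} gave a related example for a constant flow in a channel. Both use an explicit subsolution adapted to a symmetric stationary flow. Theorem~\ref{thm:classical} removes the symmetry, and Theorem~\ref{thm:main} removes the need for a classical solution.

\textit{From subsolutions to solutions.}
Demmel and Wiedemann \cite{DW26} recently proved that every $L^2$ datum on the torus has an admissible weak solution. They observe that non-uniqueness there is equivalent to the existence of a subsolution with an energy deficit. We borrow from them the restarting of subsolutions, their convex combination, and mollification at a time-dependent scale. As they point out, their mollification breaks down at a boundary. We mollify the velocity in time only, and treat the stress by the Meyers--Serrin method. The perturbation step uses the plane waves and staggered grids of \cite{DLS10}, in a form close to \cite{DW26}.

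\textit{Duality and moment identities.}
The minimax problem of Section~\ref{sec:duality} is a time-weighted version of the concave maximization problem of Brenier \cite{Bre18}, further developed by Vorotnikov \cite{Vor22}. We use it to extract approximate solutions from the assumption of uniqueness. Quadratic conditions such as $Q_h(u)=0$ appear in the work of Dobrokhotov and Shafarevich \cite{DS94} as obstructions to fast spatial decay in the whole space.

\textit{The no-slip inviscid limit.}
Kato \cite{Kat84} showed that convergence to a smooth Euler flow is equivalent to vanishing dissipation in a layer of width $\nu$. Unconditional results typically require symmetry or near-analyticity close to the wall, as in the short time theorems of \cite{SC98,Mae14}. Theorem~\ref{thm:threshold}\,ii) holds on any time interval, at the price of a generic force. Its Baire argument is the one of \cite{Gal26}, which goes back to \cite{Lio98}. The additional input is the density of data whose solution vanishes near the wall.

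\subsection{Notations and conventions}

\begin{itemize}
\item $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ denote the norm and inner product of $L^2(D)$; the brackets also denote duality pairings in $x$. $\Pi$ is the orthogonal projection onto $L^2_\sigma$.
\item For a matrix $A$, $|A|$ is the operator norm. For a matrix field, $(\dv A)_i=\sum_j\partial_jA_{ij}$. Inequalities between symmetric matrices are in the sense of quadratic forms. $\sD(V)$ is the symmetric part of $\nabla V$.
\item $H^s(D)$ consists of restrictions of elements of $H^s(\R^d)$. Fields with compact support in $D$ are extended by zero. The force is extended by $f_t=f_T$ for $t>T$.
\item $C_w([0,\tau];L^2_\sigma)$ is the space of weakly continuous maps, with weak convergence uniform in time.
\item A \emph{test flow} on a compact interval $I$ is a smooth, divergence free field $V$ on $I\times D$ which vanishes outside a fixed compact subset of $D$. Its residual is
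\[
E(V):=\Pi\big(\partial_tV+(V\cdot\nabla)V-f\big).
\]
\end{itemize}

\subsection{Structure of the paper}
Section~\ref{sec:sub} introduces subsolutions and rigid data. Section~\ref{sec:duality} contains the duality argument. The three theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:further} gives a consequence for planar flows. The convex integration is carried out in Appendix~\ref{app}.

\section{Subsolutions and rigid data}\label{sec:sub}

For $\varphi\in C_c^\infty(D;\R^d)$ and $q\in(1,\infty)$, Korn's inequality on $\R^d$ gives $\|\nabla\varphi\|_{L^q}\leq C_q\|\sD(\varphi)\|_{L^q}$. We use two consequences, neither of which needs any regularity of $D$. First, by Morrey's inequality,
\begin{equation}\label{eq:morrey}
|\varphi(x)|\leq C_\alpha\,\sd(x)^\alpha\,\|\sD(\varphi)\|_{L^\infty}\qquad\forall\,\alpha\in(0,1).
\end{equation}
Second, by the Hahn--Banach theorem, every $g\in W^{-1,r}(D;\R^d)$ with $r\in(1,\infty)$ can be written as
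\begin{equation}\label{eq:antidiv}
g=\dv S,\qquad S\text{ symmetric},\qquad\|S\|_{L^r}\leq C_r\|g\|_{W^{-1,r}}.
\end{equation}
For $r=2$ we choose $S=\cR g$, with $\cR$ a bounded linear operator.

\begin{definition}\label{def:sub}
A \emph{subsolution} on $[0,\tau]$ with datum $u_0$ is a pair $(v,F)$, where $v\in C_w([0,\tau];L^2_\sigma)$ and $(F_t)$ is a weakly measurable family of symmetric matrix-valued measures on $D$, such that
\[
\langle v_t,\varphi\rangle=\langle u_0,\varphi\rangle+\int_0^t\big[\langle F_r,\nabla\varphi\rangle+\langle f_r,\varphi\rangle\big]\dd r\qquad\forall\,\varphi\in\cV,\ t\in[0,\tau],
\]
and, for almost every $t$,
\[
F_t\geq v_t\otimes v_t,\qquad\tr F_t(D)\leq\cE_v(t).
\]
We write $R:=F-v\otimes v$. The datum $u_0$ is \emph{rigid} on $[0,\tau]$ if every subsolution satisfies $\|v_t\|^2=\cE_v(t)$ for all $t\in[0,\tau]$.
\end{definition}

Admissible weak solutions are subsolutions with $R=0$. The first and second moments of an admissible measure-valued solution \cite{BDLS11} form a subsolution, and $R=0$ means that there is neither oscillation nor concentration. All subsolutions satisfy $\|v_t\|\leq\|u_0\|+\int_0^t\|f_r\|\dd r$. By Jensen's inequality, and since $\cE_v$ is affine in $v$, countable convex combinations of subsolutions are subsolutions.

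\begin{lemma}\label{lem:existence}
Every $u_0\in L^2_\sigma$ has a subsolution on $[0,\tau]$. If $u_0$ is rigid, every subsolution is a weak solution in $C([0,\tau];L^2_\sigma)$.
\end{lemma}

\begin{proof}
Take a sequence in $\cV$ whose span is dense in $\cV$ for the $C^1$ norm. The corresponding Galerkin approximations $v^N$ satisfy the energy balance and are precompact in $C_w([0,\tau];L^2_\sigma)$. Along a subsequence, $v^N\to v$ and $v^N\otimes v^N\to F$ weakly as measures on $[0,\tau]\times D$, and the conditions of Definition~\ref{def:sub} pass to the limit. In the rigid case $R=0$ and $t\mapsto\|v_t\|$ is continuous, so $v$ is strongly continuous.
\end{proof}

\begin{lemma}[Relative energy]\label{lem:relative}
Let $(v,F)$ be a subsolution and $V$ a test flow on $[0,\tau]$. Set $z:=v-V$ and
\[
H(t):=\cE_v(t)-2\langle v_t,V_t\rangle+\|V_t\|^2=\|z_t\|^2+\big(\cE_v(t)-\|v_t\|^2\big).
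\]
Then $H$ is absolutely continuous and
\begin{equation}\label{eq:relative}
H'=-2\langle\sD(V),z\otimes z+R\rangle-2\langle E(V),z\rangle .
\end{equation}
Consequently
\begin{equation}\label{eq:stability}
H(t)^{1/2}\leq\exp\Big(\int_0^t\|\sD(V_r)\|_{L^\infty}\dd r\Big)\Big(\|u_0-V_0\|+\int_0^t\|E(V_r)\|\dd r\Big).
\end{equation}
\end{lemma}

\begin{proof}
Test the equation with $V$. Since $v_t\in L^2_\sigma$ is orthogonal to $\nabla|V_t|^2$,
\begin{equation}\label{eq:algebra}
\langle v\otimes v,\nabla V\rangle=\langle z\otimes z,\sD(V)\rangle+\langle(V\cdot\nabla)V,z\rangle,
\end{equation}
and \eqref{eq:relative} follows. As $\|z_t\|^2+\tr R_t(D)\leq H(t)$, Gr\"onwall's lemma gives \eqref{eq:stability}.
\end{proof}

The next statement reduces non-uniqueness to a question about the convex set of subsolutions. It is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:wild}
Let $f\in C([0,T];L^2)$. If there is no $\tau>0$ such that $u_0$ is rigid on $[0,\tau]$, then $u_0$ is wild.
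\end{proposition}

\section{Approximation of rigid solutions by test flows}\label{sec:duality}

Estimate \eqref{eq:stability} deduces uniqueness from the existence of good test flows. Here we argue in the opposite direction.

\begin{proposition}\label{prop:duality}
Let $u_0$ be rigid on $[0,\tau]$ and let $u$ be a subsolution. Let $J\subset[0,\tau)$ be a compact interval of positive length, $m\geq1$ and $\eps>0$. Then there are a compact interval $I\subset J$ of positive length and a test flow $V$ on $I$ such that
\begin{equation}\label{eq:certificate}
\int_I\|\sD(V_t)\|_{L^\infty}\dd t\leq d,\qquad\sup_{t\in I}\|u_t-V_t\|+\int_I\|E(V_t)\|\dd t\leq\eps|I|^m .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\beta>0$, to be chosen at the end.

\textit{Step 1: A minimax argument.}
Let $\cK$ be the convex set of pairs $\mathbf x=(v,F)$, where $v\in L^2([0,\tau];L^2_\sigma)$ and $F$ is a finite symmetric matrix-valued measure on $[0,\tau]\times\overline D$ with $F\geq v\otimes v$. We give $\cK$ the weak topology in $v$ and the weak-$\ast$ topology in $F$. Let $\cY$ be the convex set of pairs $\mathbf y=(\rho,\phi)$, where
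\[
\rho\in C^\infty([0,\tau]),\quad\rho(\tau)=0,\quad\rho'\leq-1,\qquad\phi\in C_c^\infty([0,\tau)\times D;\R^d),\quad\nabla\cdot\phi=0 .
\]
Define
\begin{align*}
\cL(\mathbf x,\mathbf y):={}&\int(-\rho'\,\Id+2\nabla\phi):\mathrm dF+\int_0^\tau\rho'\cE_v\dd t\\
&+2\int_0^\tau\big[\langle\partial_t\phi,v\rangle+\langle f,\phi\rangle\big]\dd t+2\langle u_0,\phi_0\rangle .
\end{align*}
This is affine in each variable and continuous in $\mathbf x$. For $\mathbf y_0:=(\tau-t,0)$ we have $\cL(\mathbf x,\mathbf y_0)=M-\int_0^\tau\cE_v\dd t\geq M-C-C\sqrt M$, where $M$ is the total mass of $\tr F$. Hence $\{\cL(\cdot,\mathbf y_0)\leq-\beta\}$ is compact.

Suppose that some $\mathbf x$ satisfies $\cL(\mathbf x,\mathbf y)\leq-\beta$ for all $\mathbf y\in\cY$. Taking large multiples of $\phi$ shows that $(v,F)$ solves the linear equation of Definition~\ref{def:sub} with datum $u_0$. Since $-\rho'-1$ is an arbitrary nonnegative smooth function, the time marginal of $\tr F$ is at most $\cE_v(t)\dd t$. So, after restricting $F$ to $D$ and changing $v$ on a null set of times, $\mathbf x$ is a subsolution. But
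\[
\int_0^\tau\big(\|v_t\|^2-\cE_v(t)\big)\dd t\leq\cL(\mathbf x,\mathbf y_0)\leq-\beta,
\]
which contradicts rigidity.

By compactness there are therefore $\mathbf y_1,\dots,\mathbf y_n$ such that the convex set $\{(\cL(\mathbf x,\mathbf y_i))_{i=0}^n:\mathbf x\in\cK\}$ is disjoint from $(-\infty,-\beta]^{n+1}$. Separating these two sets in $\R^{n+1}$ gives a convex combination $\mathbf y=(\rho,\phi)$ of the $\mathbf y_i$ such that
\begin{equation}\label{eq:lower}
\cL(\mathbf x,\mathbf y)\geq-\beta\qquad\forall\,\mathbf x\in\cK .
\end{equation}

\textit{Step 2: The multiplier is an approximate solution.}
Let $V:=\phi/\rho$. This is a test flow on $[0,\tau]$, because $\phi$ vanishes near $t=\tau$. Put
\[
z:=v-V,\qquad R:=F-v\otimes v,\qquad A:=-\rho'\,\Id+2\rho\,\sD(V).
\]
We have $\int_0^\tau\rho'\cE_v\dd t=-\rho(0)\|u_0\|^2-2\int_0^\tau\rho\langle f,v\rangle\dd t$. Using \eqref{eq:algebra} and integrating $(\rho\|V\|^2)'$ in time, we obtain
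\begin{equation}\label{eq:L}
\cL(\mathbf x,\mathbf y)=-\rho(0)\|u_0-V_0\|^2+\int A:\mathrm dR+\int_0^\tau\big[\langle A,z\otimes z\rangle+2\rho\langle E(V),z\rangle\big]\dd t .
\end{equation}
In \eqref{eq:lower} we are free to choose any $z\in L^2([0,\tau];L^2_\sigma)$ and any measure $R\geq0$. We make three choices.

First, taking $z=0$ and $R$ a large point mass shows that $A\geq0$ everywhere. Since $\tr A=d|\rho'|$, it follows that $A\leq d|\rho'|\,\Id$ and
\begin{equation}\label{eq:c1}
\|\sD(V_t)\|_{L^\infty}\leq\frac d2\,\frac{|\rho'(t)|}{\rho(t)}\qquad\text{for }t<\tau.
\end{equation}
Second, taking $R=0$ and $z=-\rho E(V)/(d|\rho'|)$ gives
\begin{equation}\label{eq:c2}
\int_0^\tau\frac{\rho^2}{|\rho'|}\|E(V_t)\|^2\dd t\leq d\beta .
\end{equation}
Third, take $R=0$, with $z=u-V$ on $[0,t]$ and $z=0$ afterwards. By rigidity, the relative energy of $u$ is $H=\|u-V\|^2$. By \eqref{eq:relative}, the last integrand in \eqref{eq:L} equals $-(\rho H)'$ on $[0,t]$. Hence $\cL=-\rho(t)H(t)$, and
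\begin{equation}\label{eq:c3}
\rho(t)\|u_t-V_t\|^2\leq\beta\qquad\forall\,t\in[0,\tau].
\end{equation}

\textit{Step 3: Choice of the interval.}
Let $b:=\tau-\max J>0$ and $\rho_*:=\rho(\max J)\geq b$. The intervals
\[
I_k:=\{t\in J:2^k\rho_*\leq\rho(t)\leq2^{k+1}\rho_*\},\qquad k\geq0,
\]
cover $J$. So one of them, $I=I_k$, has $|I|\geq|J|/(2(k+1)^2)$. On this interval \eqref{eq:c1} gives the first bound in \eqref{eq:certificate}. Since $\int_I|\rho'|\rho^{-2}\dd t\leq2^{-k}/b$, estimates \eqref{eq:c2}--\eqref{eq:c3} and the Cauchy--Schwarz inequality give
\[
\sup_{t\in I}\|u_t-V_t\|+\int_I\|E(V_t)\|\dd t\leq2\big(d\beta2^{-k}/b\big)^{1/2}.
\]
The sequence $2^{-k/2}(k+1)^{2m}$ is bounded. Thus the right-hand side is at most $\eps|I|^m$, whatever the value of $k$, once $\beta$ is small in terms of $\eps,m,d,b$ and $|J|$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

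\subsection{Proof of Theorem~\ref{thm:main}}

We prove the key identity with a force, as it is also needed for Theorem~\ref{thm:threshold}. Fix $s\in(1-\kappa/2,1]$ and set $\gamma:=s+\kappa/2-1>0$.

Let $A$ be a smooth matrix field on $\R^d$ supported in $\overline{D_{C\delta}}$, with $|A|\leq C$ and $|\dv A|\leq C/\delta$, and vanishing outside $D$. By \eqref{eq:domain}, the norm of $\dv A$ is $O(\delta^{\kappa/2-1})$ in $L^2$ and $O(\delta^{\kappa/2})$ in $H^{-1}(\R^d)$. By interpolation,
\begin{equation}\label{eq:interp}
\|\dv A\|_{H^{-s}(\R^d)}\leq C'\delta^\gamma .
\end{equation}

Fix a harmonic polynomial $h$. Since $\nabla h$ is divergence free on $\R^d$, there is a skew-symmetric polynomial matrix field $B$ with $\dv B=\nabla h$. Choose $\chi_\delta\in C_c^\infty(D;[0,1])$ equal to $1$ on $D\setminus D_\delta$, with $|\nabla\chi_\delta|\leq C/\delta$. Applying \eqref{eq:interp} to $(\chi_\delta-\chi_{\delta'})B$ for $\delta/2\leq\delta'\leq\delta$ and summing over dyadic scales, we obtain a bounded linear functional $\Lambda_h$ on $H^s(D)$ such that
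\begin{equation}\label{eq:Lambda}
\big|\langle g,\dv(\chi_\delta B)\rangle-\Lambda_h(g)\big|\leq C\delta^\gamma\|g\|_{H^s}.
\end{equation}

\begin{proposition}\label{prop:kelvin}
Let $f\in C([0,T];H^s(D))$, let $u_0$ be rigid on $[0,\tau]$ and let $u$ be a subsolution. Then
\[
Q_h(u_t)+\Lambda_h(f_t)=0\qquad\forall\,t\in[0,\tau].
\]
\end{proposition}

\begin{proof}
Fix a compact interval $J\subset[0,\tau)$ of positive length and a small $\eps>0$. Apply Proposition~\ref{prop:duality} with $m=8/\kappa$, and set $\delta:=(\eps|I|^m)^{1/2}$. The constants below do not depend on $\eps$, $I$ or $V$.

\textit{Step 1: A transported test field.}
Let $X_t$ be the flow of $V$ on $\R^d$, starting from the identity at $t=\min I$. It preserves volume and is the identity outside a compact subset of $D$. The growth of $|\nabla X_t\,\xi|$ depends only on $\sD(V)$, so by \eqref{eq:certificate} both $X_t$ and $X_t^{-1}$ are $e^d$-Lipschitz. In particular $X_t(D_\delta)\subset D_{e^d\delta}$.

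Set $B^\delta:=(1-\chi_\delta)B$ and push it forward:
\[
B^\delta_t:=(\nabla X_t\,B^\delta\,\nabla X_t^{\mathsf T})\circ X_t^{-1},\qquad\zeta_t:=\dv B^\delta_t=(\nabla X_t\,\dv B^\delta)\circ X_t^{-1}.
\]
The last equality holds because $B^\delta$ is skew-symmetric and $X_t$ preserves volume. The field $\zeta_t$ is divergence free on $\R^d$ and solves
\begin{equation}\label{eq:lie}
\partial_t\zeta+(V\cdot\nabla)\zeta=(\zeta\cdot\nabla)V .
\end{equation}
Inside $D$ it is bounded by $C/\delta$ and vanishes outside $D_{e^d\delta}$. It equals $\nabla h$ outside a compact subset of $D$. Therefore
\[
\psi_t:=\nabla h-\zeta_t=\dv(\chi_\delta B)+\dv(B^\delta-B^\delta_t)
\]
belongs to $\cV$, and $\|\psi_t\|\leq C/\delta$. By \eqref{eq:Lambda}, and by \eqref{eq:interp} applied to $B^\delta-B^\delta_t$,
\begin{equation}\label{eq:forceterm}
|\langle f_t,\psi_t\rangle-\Lambda_h(f_t)|\leq C\delta^\gamma .
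\end{equation}

\textit{Step 2: Kelvin's theorem.}
Write $a:=\partial_tV+(V\cdot\nabla)V$. As $V$ is divergence free with compact support, $\langle a,\nabla h\rangle=-Q_h(V)$. By \eqref{eq:lie},
\[
\frac{\mathrm d}{\mathrm dt}\langle V,\zeta\rangle=\langle a,\zeta\rangle+\frac12\int\zeta\cdot\nabla|V|^2\dd x=\langle a,\zeta\rangle .
\]
Since $\psi_t\in\cV$, we also have $\langle a-f,\psi\rangle=\langle E(V),\psi\rangle$. Together these give
\begin{equation}\label{eq:kelvin}
Q_h(V)+\langle f,\psi\rangle=-\frac{\mathrm d}{\mathrm dt}\langle V,\zeta\rangle-\langle E(V),\psi\rangle .
\end{equation}
By \eqref{eq:morrey} with $\alpha=1-\kappa/2$ and by \eqref{eq:domain},
\begin{equation}\label{eq:circ}
|\langle V_t,\zeta_t\rangle|\leq C\delta^{\kappa/2}\|\sD(V_t)\|_{L^\infty}.
\end{equation}
It is essential that this bound is linear in $\|\sD(V_t)\|_{L^\infty}$, which we control only in $L^1(I)$.

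\textit{Step 3: Averaging in time.}
Take a smooth $\theta\geq0$ supported in the interior of $I$, with $\int\theta\dd t=1$, $\theta\leq C/|I|$ and $|\theta'|\leq C/|I|^2$. Integrate \eqref{eq:kelvin} against $\theta$. By \eqref{eq:certificate} we have $|Q_h(V_t)-Q_h(u_t)|\leq C\delta^2$ and $\int_I\|E(V_t)\|\dd t\leq\delta^2$. With \eqref{eq:forceterm} and \eqref{eq:circ}, we get
\[
\Big|\int_I\theta\,\big(Q_h(u_t)+\Lambda_h(f_t)\big)\dd t\Big|\leq C\Big(\frac{\delta^{\kappa/2}}{|I|^2}+\frac{\delta}{|I|}+\delta^\gamma+\delta^2\Big).
\]
Here $\delta^{\kappa/2}=\eps^{\kappa/4}|I|^2$ and $\delta=\eps^{1/2}|I|^{4/\kappa}$, so the right-hand side tends to $0$ with $\eps$. The function $t\mapsto Q_h(u_t)+\Lambda_h(f_t)$ is continuous by Lemma~\ref{lem:existence}, so it has a zero in $J$. As $J$ is arbitrary, it vanishes identically.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $Q_h(u_0)\neq0$, Lemma~\ref{lem:existence} and Proposition~\ref{prop:kelvin} show that $u_0$ is not rigid on any $[0,\tau]$. By Proposition~\ref{prop:wild} it is wild. Taking $h(x)=x\cdot Mx$, with $M$ symmetric and traceless, gives a).

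For b), take $h=x_1x_2$. Let $\varphi=(\partial_2\chi,-\partial_1\chi,0,\dots,0)$, where $\chi\in C_c^\infty(D)$ satisfies $\int\partial_1\chi\,\partial_2\chi\dd x\neq0$; a small bump elongated along $e_1+e_2$ will do. Then $\varphi\in\cV$ and $Q_h(\varphi)\neq0$. The continuous quadratic form $Q_h$ thus has at most two zeros on every line parallel to $\varphi$. Hence $\{Q_h\neq0\}$ is open, dense and prevalent.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:classical}}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
\textit{Step 1: Nonzero slip.}
Suppose that $U$ does not vanish on $[0,T]\times\partial D$. Then $U_{t_0}(x_0)\neq0$ for some $t_0<T$ and $x_0\in\partial D$. Take $t_0$ as initial time and suppose that $U_{t_0}$ is rigid on some interval $[t_0,t_0+\tau]$ with $t_0+\tau\leq T$. Choose $J$ so close to $t_0$ that $|U_t(x)|\geq c>0$ for $t\in J$ and $x$ near $x_0$.

Apply Proposition~\ref{prop:duality} to $u=U$ with $m=2d$, and set $\delta:=(\eps|I|^m)^{1/d}$. At some $t\in I$ we have $\|\sD(V_t)\|_{L^\infty}\leq d/|I|$. By \eqref{eq:morrey}, $|V_t|\leq C\delta^{1/2}/|I|=C\eps^{1/(2d)}$ on $D_\delta$. On the set $D\cap\{|x-x_0|<\delta\}$, whose volume is comparable to $\delta^d$, we thus have $|U_t-V_t|\geq c/2$ for small $\eps$. This gives $\|U_t-V_t\|\geq c'\delta^{d/2}$, whereas \eqref{eq:certificate} says $\|U_t-V_t\|\leq\delta^d$. For small $\eps$ this is a contradiction.

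By Proposition~\ref{prop:wild}, $U_{t_0}$ is wild on $[t_0,T]$. Following $U$ up to time $t_0$ and then any of these solutions gives infinitely many admissible solutions with datum $U_0$.

\textit{Step 2: Zero slip.}
Suppose $U=0$ on $\partial D$. The Poincar\'e lemma along the normal lines gives $U=\dv B$ in a collar of $\partial D$, with $B$ smooth, skew-symmetric and $O(\sd^2)$. Let $\chi_\delta$ be a cutoff as above, with $|\nabla^2\chi_\delta|\leq C/\delta^2$. The test flows $U-\dv((1-\chi_\delta)B)$ equal $U$ outside $D_\delta$ and are uniformly Lipschitz in $(t,x)$. By dominated convergence, the equation for a subsolution may be tested with $U$. So Lemma~\ref{lem:relative} holds with $V=U$, and \eqref{eq:stability} gives uniqueness.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:threshold}}

We use the classical global regularity theorem \cite{Kat67,Tem75}: if $D\subset\R^2$ is smooth, $u_0\in\cV$ and $f\in C^\infty([0,T]\times\overline D)$, then \eqref{eq:euler} has a solution $U\in C^\infty([0,T]\times\overline D)$.

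\begin{lemma}\label{lem:density}
Let $D\subset\R^2$ be smooth and $0\leq s\leq1/2$. The pairs $(u_0,f)$ for which \eqref{eq:euler} is solved by a test flow are dense in $\cX^s$.
\end{lemma}

\begin{proof}
It suffices to approximate $(u_0,f)$ with $u_0\in\cV$ and $f$ smooth. Let $U$ be the smooth solution. In a collar of $\partial D$ we can write $U=\nabla^\perp\Psi$ with $\Psi=0$ on $\partial D$. There $\Psi=\sd\,b$ and $U\cdot\nabla\sd=\sd\,\tilde b$, with $b,\tilde b$ smooth.

Let $a_0$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,+\infty)$. For small $\delta$ put $a(r):=a_0(\log r/\log\delta)$ and
\[
W:=-\nabla^\perp\big(a(\sd)\Psi\big)=-a(\sd)\,U-(r\partial_ra)(\sd)\,b\,\nabla^\perp\sd .
\]
Then $V:=U+W$ vanishes on $D_{\delta^2}$, so it is a test flow. Also $V_0=u_0$ for small $\delta$. It solves \eqref{eq:euler} with force $f+g$, where
\[
g:=\partial_tW+(V\cdot\nabla)W+(W\cdot\nabla)U .
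\]
We have $V\cdot\nabla\sd=(1-a(\sd))\,\sd\,\tilde b$. Thus $V\cdot\nabla$ acts on functions of $\sd$ as $(1-a)\tilde b\,r\partial_r$. It follows that $g$ is a finite sum of terms $\alpha(\sd)\,c(t,x)$, where $c$ is smooth and independent of $\delta$, and $\alpha$ is a nonempty product of functions $(r\partial_r)^ka$, $k\leq2$.

Each such $\alpha$ is uniformly bounded, vanishes for $r\geq\delta$, is constant for $r\leq\delta^2$, and satisfies $|r\alpha'|\leq C/|\log\delta|$. Hence the function $(x,y)\mapsto\alpha\big(\sqrt{\sd(x)^2+y^2}\big)$ has squared norm in $H^1(D\times(0,1))$ at most
\[
C\delta^2+\frac{C}{|\log\delta|^2}\int_{\delta^2}^\delta\frac{\mathrm dr}{r}\leq\frac{C'}{|\log\delta|}.
\]
By the trace theorem, $\alpha(\sd)\to0$ in $H^{1/2}(D)$. So $g\to0$ in $C([0,T];H^{1/2})$ as $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
\textit{Step 1: The case $s>1/2$.}
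Here $\kappa=1$, and Proposition~\ref{prop:kelvin} applies with exponent $\min(s,1)$. Take $h=x_1x_2$. By Propositions~\ref{prop:kelvin} and~\ref{prop:wild}, $u_0$ is wild whenever $Q_h(u_0)+\Lambda_h(f_0)\neq0$. This condition is open in $\cX^s$. For fixed $f$, it fails at no more than two points of each line parallel to the field $\varphi$ from the proof of Theorem~\ref{thm:main}. This proves i).

\textit{Step 2: Well-posedness for $s\leq1/2$.}
Let $\cG_k$ be the set of $(u_0,f)\in\cX^s$ for which some test flow $V$ on $[0,T]$ satisfies
\begin{equation}\label{eq:Gk}
\exp\Big(\int_0^T\|\sD(V_t)\|_{L^\infty}\dd t\Big)\Big(\|u_0-V_0\|+\int_0^T\|E(V_t)\|\dd t\Big)<\frac1k .
\end{equation}
It is open, and it is dense by Lemma~\ref{lem:density}. So $\cG:=\bigcap_k\cG_k$ is residual.

Let $(u_0,f)\in\cG$ and let $V^k$ satisfy \eqref{eq:Gk}. By \eqref{eq:stability}, every subsolution obeys
\[
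\|v_t-V^k_t\|^2+\big(\cE_v(t)-\|v_t\|^2\big)\leq k^{-2}\qquad\forall\,t\in[0,T],\ k\geq1.
\]
A subsolution exists by Lemma~\ref{lem:existence}. Hence $V^k$ converges in $C([0,T];L^2_\sigma)$ to some $u$ with $\|u_t\|^2=\cE_u(t)$, and $(u,u\otimes u)$ is the only subsolution.

\textit{Step 3: Vanishing viscosity.}
The planar Leray solutions of \eqref{eq:NS} satisfy the energy equality, and $V^k$ is a legitimate test function for them. Set
\[
H^n(t):=\|u^n_t-V^k_t\|^2+2\nu_n\int_0^t\|\nabla u^n_r\|^2\dd r .
\]
The computation leading to \eqref{eq:relative} applies to $H^n$, with $R=0$ and two additional terms:
\[
2\langle f^n-f,u^n-V^k\rangle-2\nu_n\langle u^n,\Delta V^k\rangle .
\]
For fixed $k$ both tend to zero in $L^1(0,T)$. Gr\"onwall's lemma and \eqref{eq:Gk} give $\limsup_n\sup_tH^n(t)\leq k^{-2}$. Since $\sup_t\|u_t-V^k_t\|\leq1/k$, letting $k\to\infty$ proves \eqref{eq:inviscid}.
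\end{proof}

\section{Further consequences}\label{sec:further}

In the plane we can say where the generic non-uniqueness comes from. Let $D\subset\R^2$ be smooth. Call a weak solution \emph{frictionless} if \eqref{eq:weak} holds for every divergence free $\varphi\in C^\infty(\overline D)$ tangent to $\partial D$. This means that no tangential momentum is exchanged with the wall. Smooth solutions are frictionless.

\begin{corollary}\label{cor:friction}
Let $D\subset\R^2$ be smooth and $f=0$. For a residual set of $u_0\in L^2_\sigma$ there are infinitely many energy-conserving weak solutions, and exactly one admissible weak solution is frictionless.
\end{corollary}

\begin{proof}
For frictionless solutions, Lemma~\ref{lem:relative} holds with any smooth solution $U$ in place of $V$, so the argument of \cite{Gal26} applies. Let $L(U):=\exp\int_0^T\|\sD(U_t)\|_{L^\infty}\dd t$. For a residual set of $u_0$ there are smooth solutions $U^k$ with $L(U^k)\|u_0-U^k_0\|<1/k$. Using the smaller of $L(U^j)$ and $L(U^k)$ in \eqref{eq:stability}, we get $\sup_t\|U^j_t-U^k_t\|\leq1/j+1/k$. The limit of $U^k$ is a conservative frictionless solution. By \eqref{eq:stability}, every admissible frictionless solution equals it. It remains to intersect with the open dense set of Theorem~\ref{thm:main}.
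\end{proof}

\begin{remark}
Proposition~\ref{prop:kelvin} imposes infinitely many constraints on a rigid solution. For $d=2$ and $f=0$, taking for $h$ the real and imaginary parts of $(x_1+ix_2)^{k+2}$, they read
\[
\int_D(u^1_t+iu^2_t)^2(x_1+ix_2)^k\dd x=0\qquad\text{for all integers }k\geq0\text{ and all }t\in[0,\tau].
\]
\end{remark}

\begin{remark}
By the Kuratowski--Ulam theorem, Theorem~\ref{thm:threshold}\,ii) gives a residual set of forces in $C([0,T];H^{1/2})$, for each of which generic initial data are well-posed. By part i), none of these forces lies in $C([0,T];H^s)$ with $s>1/2$. In particular the zero force is exceptional, in contrast with the case without boundary.
\end{remark}

\appendix

\section{Some useful results}\label{app}

This appendix proves Proposition~\ref{prop:wild}. We call a subsolution on $[0,T]$ \emph{regular} if $v\in C((0,T];L^2_\sigma)$ and $R\in C((0,T];L^1(D))$. We often use two facts: $S+|S|\,\Id\geq0$ for symmetric $S$, and adding a scalar function times $\Id$ to $F$ does not affect the equation.

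\begin{lemma}\label{lem:regularize}
If $u_0$ is not rigid on any interval $[0,\tau]$, there is a regular subsolution on $[0,T]$ such that
\[
\sigma(t):=\cE_v(t)-\int_D\tr F_t\dd x>0\qquad\forall\,t\in(0,T].
\]
\end{lemma}

\begin{proof}
\textit{Step 1: Spare energy at all positive times.}
There are $t_k\to0^+$ and subsolutions $(v^k,F^k)$ on $[0,t_k]$ with $\gamma_k:=\cE_{v^k}(t_k)-\|v^k_{t_k}\|^2>0$. Continue them up to time $T+1$ by Lemma~\ref{lem:existence}, with datum $v^k_{t_k}$. Then $\tr F^k_t(D)\leq\cE_{v^k}(t)-\gamma_k$ for almost every $t>t_k$. The subsolution $(v,F):=\sum_{k\geq1}2^{-k}(v^k,F^k)$ satisfies
\[
\tr F_t(D)\leq\cE_v(t)-\gamma(t),\qquad\gamma(t):=\sum_{t_k<t}2^{-k}\gamma_k .
\]
The function $\gamma$ is nondecreasing and positive for $t>0$.

\textit{Step 2: Mollification in time.}
Let $\eta\in C_c^\infty(0,1)$ be a probability density. Let $\ell$ be smooth on $(0,T]$, with $\ell(0^+)=0$ and $0<\ell'\leq\min(1,1/T)$. Define
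\[
\bar v_t:=\int_0^1\eta(r)\,v_{t+r\ell(t)}\dd r,\qquad(\bar F_t,\bar f_t):=\int_0^1\eta(r)\,(1+r\ell'(t))\,(F,f)_{t+r\ell(t)}\dd r .
\]
Then $\bar v\in C^\infty((0,T];L^2_\sigma)$ and $\bar v_t\rightharpoonup u_0$ as $t\to0$. By Jensen's inequality, $\bar F\geq\bar v\otimes\bar v$. By the chain rule, for every $t\in(0,T]$,
\begin{equation}\label{eq:static}
\langle\bar F_t,\nabla\varphi\rangle=\langle g_t,\varphi\rangle\quad\forall\,\varphi\in\cV,\qquad\text{where }g_t:=\partial_t\bar v_t-\bar f_t\in L^2 .
\end{equation}
Since $f$ is strongly and $v$ weakly continuous, there is a modulus of continuity $\omega$, independent of $\ell$, such that
\[
\big(\tr\bar F_t(D)-\cE_{\bar v}(t)+\gamma(t)\big)^++\|\bar f_t-f_t\|\leq C\ell'(t)+\omega(\ell(t)).
\]
Given $\eps>0$, we choose $\ell'$ so small near each time that the right-hand side is at most $\eps\gamma(t)$ on $(0,T]$.

\textit{Step 3: Removing the singular part of the stress.}
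Fix $t\in(0,T]$ and omit it from the notation. We claim that there is $F^\sharp\in L^1(D)$ which satisfies \eqref{eq:static} in place of $\bar F$, with
\[
F^\sharp\geq\bar v\otimes\bar v,\qquad\int_D\tr F^\sharp\dd x\leq\tr\bar F(D)+\eps\gamma .
\]
By de Rham's theorem, $G:=\bar F+p\,\Id$ satisfies $\dv G=-g$ in $D$ for some distribution $p$. Fix $1<q<d/(d-1)$, so that measures belong to $W^{-1,q}_{\rm loc}$. Since $\Delta p=-\dv\dv\bar F-\dv g$, interior elliptic regularity gives $G\in W^{-1,q}_{\rm loc}(D)$.

Let $(\chi_i)\subset C_c^\infty(D)$ be a locally finite partition of unity. Let $\eta_i$ be spatial mollifiers, with radii so small that the sums below are locally finite and each term has compact support in $D$. Put $g_i:=\dv(\chi_iG)=G\nabla\chi_i-\chi_ig$. Then $g_i\in W^{-1,q}$ and $\sum_ig_i=-g$. Therefore
\[
\dv\sum_i\eta_i*(\chi_iG)+g=\sum_i(\eta_i*g_i-g_i).
\]
Shrinking the radii makes the right-hand side arbitrarily small in $W^{-1,q}(D)$. By \eqref{eq:antidiv} it equals $-\dv S$, with $S$ arbitrarily small in $L^1$. In the same way we make $S':=\bar v\otimes\bar v-\sum_i\eta_i*(\chi_i\,\bar v\otimes\bar v)$ arbitrarily small in $L^1$. The claim holds with
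\[
F^\sharp:=\sum_i\eta_i*(\chi_i\bar F)+S+(|S|+|S'|)\,\Id .
\]

\textit{Step 4: Patching in time.}
For $t_0\in(0,T]$, let $F^\sharp_{t_0}$ be given by Step 3. Set $S_t:=-\cR(\partial_t\bar v_t-f_t-g_{t_0})$ and
\[
F^{t_0}_t:=F^\sharp_{t_0}+S_t+\big(|S_t|+|\bar v_t\otimes\bar v_t-\bar v_{t_0}\otimes\bar v_{t_0}|\big)\,\Id .
\]
This is continuous in $t$ with values in $L^1$. It satisfies $F^{t_0}_t\geq\bar v_t\otimes\bar v_t$ and $\langle F^{t_0}_t,\nabla\varphi\rangle=\langle\partial_t\bar v_t-f_t,\varphi\rangle$ for $\varphi\in\cV$. Moreover $\|S_{t_0}\|\leq C\eps\gamma(t_0)$. If $\eps$ was fixed small enough, depending only on $D$, then $\int_D\tr F^{t_0}_t\dd x<\cE_{\bar v}(t)$ for $t$ near $t_0$. These properties survive convex combinations. Gluing the $F^{t_0}$ by a partition of unity on $(0,T]$ gives the required subsolution, with velocity $\bar v$.
\end{proof}

Now fix a continuous $\mu$ with $0\leq\mu<\sigma$ on $(0,T]$, and set
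\[
\Delta_v(t):=\cE_v(t)-\mu(t)-\|v_t\|^2 .
\]
Let $\cA$ be the set of regular subsolutions, written as pairs $(v,R)$, with $\int_D\tr R_t\dd x<\Delta_v(t)$ on $(0,T]$. It contains the subsolution of Lemma~\ref{lem:regularize}.

\begin{lemma}\label{lem:perturb}
Let $c:=1/(16d\,2^d)$, $(v,R)\in\cA$ and $\tau\in(0,T)$. There is a sequence $(v+W^N,R^N)\in\cA$ such that $W^N\to0$ in $C_w([0,T];L^2_\sigma)$ and
\[
\|W^N_t\|^2\leq\Delta_v(t),\qquad\Delta_{v+W^N}(t)\leq(1-c)\Delta_v(t)\qquad\forall\,t\in[\tau,T].
\]
\end{lemma}

\begin{proof}
After adding a function of time times $\Id$ to $R$, we may assume that on $K:=[\tau/2,T]$
\begin{equation}\label{eq:margin}
\tfrac12\Delta_v\leq\int_D\tr R\dd x\leq\Delta_v-m_0,\qquad m_0>0 .
\end{equation}

Divide $\R^d$ into cubes of side $l$, coloured as a chessboard. Divide time into intervals of length $l$, shifted by $l/2$ over the cubes of one colour. This gives space-time cells $Z$. Approximate $v$ and $R$ on $K$ by continuous fields with compact support in $D$, and sample these on a fine grid. We obtain fields $\tilde v$ and $\tilde R\geq0$ with three properties:
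\begin{itemize}
\item they are constant on each cell, and vanish on cells whose cube is not compactly contained in $D$;
\item $\sup_{t\in K}(\|v_t-\tilde v_t\|+\|R_t-\tilde R_t\|_{L^1})$ is as small as we wish;
\item for each $t\in K$, each colour carries at least a third of $\int_D\tr\tilde R_t\dd x$.
\end{itemize}
Below, ``small'' means arbitrarily small uniformly on $K$, when this approximation is chosen first and $N$ is then taken large.

Let $\lambda_Z$ be the largest eigenvalue of $\tilde R$ on $Z$, $\xi_Z$ a unit eigenvector for it, and $k_Z\perp\xi_Z$ a unit vector. Let $\chi_Z\in C_c^\infty(Z;[0,1])$ equal $1$ on the concentric cell of half the size. Let $\theta$ be a smooth function of time with values in $[0,1]$, equal to $0$ for $t\leq\tau/2$ and to $1$ for $t\geq\tau$. Set $a_Z:=\theta\chi_Z\sqrt{\lambda_Z}$, $\vartheta_Z:=Nk_Z\cdot(x-t\tilde v|_Z)$ and
\[
W=W^N:=-\frac1N\sum_Z\dv\big[a_Z(\xi_Z\otimes k_Z-k_Z\otimes\xi_Z)\cos\vartheta_Z\big].
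\]
Then $W$ is a test flow, and $W=W^0+O(1/N)$ uniformly, where $W^0:=\sum_Za_Z\xi_Z\sin\vartheta_Z$. Note that $W^0\otimes W^0\leq\tilde R$.

On each cell $(\partial_t+\tilde v\cdot\nabla)\vartheta_Z=0$. So both $W$ and $(\partial_t+\tilde v\cdot\nabla)W$ are bounded and tend weakly to zero, uniformly in time. By the compactness of $L^2\subset H^{-1}$, the stress $S:=-\cR\big((\partial_t+\tilde v\cdot\nabla)W\big)$ tends to zero in $C([0,T];L^2)$.

The velocity $v+W$ solves the linear equation with flux $F+\tilde v\otimes W+W\otimes\tilde v+S$. Subtracting $(v+W)\otimes(v+W)$ from this flux leaves
\[
R^0:=R-W\otimes W+(\tilde v-v)\otimes W+W\otimes(\tilde v-v)+S .
\]
It differs from $\tilde R-W^0\otimes W^0\geq0$ by a term which is small in $L^1$, so its negative part $(R^0)^-$ is small in $L^1$. Define $R^N:=R^0+|(R^0)^-|\,\Id\geq0$. Nothing has changed for $t\leq\tau/2$. On $K$ we have
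\[
\int_D\tr R^N\dd x=\int_D\tr R\dd x-\|W\|^2+\text{small},\qquad\Delta_{v+W}=\Delta_v-\|W\|^2+\text{small}.
\]
By \eqref{eq:margin}, $(v+W,R^N)\in\cA$ and $\|W\|^2\leq\Delta_v$ on $K$.

Finally, at each time $t\geq\tau$, the cells of one colour are in the middle half of their time interval. Since $\lambda_Z\geq\tr\tilde R/d$,
\[
\|W_t\|^2=\frac12\sum_Z\int a_Z^2\dd x+\text{small}\geq\frac{\Delta_v(t)}{12d\,2^d}-\text{small}.
\]
This gives the stated decrease of $\Delta_v$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wild}]
Let $(v^0,R^0)$ be the subsolution of Lemma~\ref{lem:regularize}. Apply Lemma~\ref{lem:perturb} repeatedly, with $\tau=T/(n+1)$ at the $n$-th step, to obtain $(v^n,R^n)\in\cA$. On each interval $[\tau,T]$ with $\tau>0$, the functions $\Delta_{v^n}$ eventually decay geometrically. Hence $R^n\to0$ in $C([\tau,T];L^1)$, and $v^n$ converges in $C([\tau,T];L^2_\sigma)$ to some $u$ with $\Delta_u=0$.

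The norms $\|v^n_t\|$ and $\|R^n_t\|_{L^1}$ are bounded uniformly on $(0,T]$. By dominated convergence, $u$ satisfies \eqref{eq:weak}. In particular $u_t\rightharpoonup u_0$ as $t\to0$. Since $\|u_t\|^2\leq\cE_u(t)\to\|u_0\|^2$, this convergence is strong. Thus $u\in C([0,T];L^2_\sigma)$ and $\|u_t\|^2=\cE_u(t)-\mu(t)$.

Each perturbation may be taken arbitrarily close to zero in $C_w([0,T];L^2_\sigma)$. We therefore obtain a sequence of such solutions converging to $v^0$ in that space. If they had only finitely many restrictions to some $[0,\tau]$, one of these would equal $v^0$ there. This is impossible, because $\Delta_{v^0}>0$ on $(0,\tau]$.
\end{proof}

\end{document}
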